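\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\calo}{\mathcal{O}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vf}{\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Failure of controllability for the heat equation\\ driven by linear multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
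\maketitle

\begin{abstract}
We answer in the negative the question whether the equation
$$dX-\Delta X\,dt=\one_{\calo_0}u\,dt+X\,dW\quad\mbox{in }(0,T)\times\calo$$
can always be steered to zero by an adapted control $u$ when the noise $W$ depends on the space variable. Let $W=a(\xi)\beta(t)$, where $\beta$ is one Brownian motion. For a dense set of coefficients $a\in C^\infty(\overline\calo)$, the equation is neither null nor approximately controllable, for any time $T$ and any control region $\calo_0$ which is not dense in $\calo$. Null controllability fails for a generic smooth $a$. These statements hold in every dimension. Both kinds of controllability also fail for all infinite dimensional noises satisfying a subexponential nondegeneracy condition, whereas null controllability holds on a cube for analytic noise. The negative results come from a local estimate, without boundary conditions, which bounds the past of a solution in a ball by its present in the same ball. It also gives solutions of the adjoint backward equation with compact support in space.

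\medskip\noindent\textbf{Keywords.} Stochastic heat equation, multiplicative noise, null controllability, unique continuation, dissipative operator.

\smallskip\noindent\emph{Mathematics Subject Classification (2020):} Primary 60H15, 93B05; Secondary 35B60.
\end{abstract}

\section{Introduction}

The subject of this paper is the controllability of the heat equation with linear multiplicative noise by one control, which acts in the drift on a part of the domain. The main result, Theorem \ref{t:main}, shows that a smooth and arbitrarily small noise can destroy both null and approximate controllability, even when the control acts everywhere outside one small ball. It is deduced from a deterministic inequality of Harnack type, Proposition \ref{p:harnack}. Proposition \ref{p:analytic} shows that the obstruction disappears for analytic noise on a cube.

Barbu and R\"ockner \cite{BR} showed that the rescaling $X=e^Wy$ turns a large class of equations $dX+A(t)X\,dt=X\,dW$ into random evolution equations, so that theorems of parabolic theory can be applied path by path. They obtained H\"older regularity in this way (see \cite{ASV} for a counterpart with transport noise). A basic theorem which does not transfer by this route is the null controllability of the heat equation, due to Lebeau and Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}, because the control obtained path by path anticipates the noise. The existence of an adapted control was investigated by Barbu, R\u{a}\c{s}canu and Tessitore \cite{BRT}, who obtained partial results. Tang and Zhang \cite{TZ} proved null controllability with a second control, acting in the diffusion term on the whole domain. L\"u \cite{Lu} proved that one control suffices if the coefficient of the noise does not depend on the space variable. For space dependent coefficients, null and approximate controllability with one control are well known problems of stochastic control theory (see the monograph \cite{LZ}), and to our knowledge both have remained open.

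As in \cite{BR}, we read It\^o's formula as a monotonicity property in a space of adapted processes. Here it says that the Laplacian is dissipative for a seminorm on test functions which is built from the solution. If the noise is far from analytic, multiplication by a smooth function is almost bounded for this seminorm. Together with the Gaussian decay of the heat kernel, this gives a three-ball inequality which is strong enough to make the data outside the ball irrelevant.

\section{Preliminaries}

Let $\calo\subset\rr^d$, $d\ge1$, be a bounded Lipschitz domain, let $\calo_0\subset\calo$ be open and nonempty, and let $H=L^2(\calo)$. We study the equation
\begin{equation}\label{e:eq}
\begin{array}{l}
dX-\Delta X\,dt=\one_{\calo_0}u\,dt+X\,dW\quad\mbox{in }(0,T)\times\calo,\\[1mm]
X=0\ \mbox{ on }(0,T)\times\partial\calo,\qquad X(0)=x\in H,
\end{array}
\end{equation}
in It\^o's sense, where
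\begin{equation}\label{e:W}
W(t,\xi)=\sum_ja_j(\xi)\beta_j(t).
\end{equation}
The $\beta_j$ are finitely or countably many independent Brownian motions with respect to a filtration $(\calf_t)_{t\ge0}$ on $(\Omega,\calf,\mathbb P)$ satisfying the usual conditions. A \emph{control} is a progressively measurable $u\in L^2((0,T)\times\Omega;H)$. Under Hypothesis (i) below, \eqref{e:eq} has a unique solution
$$X^{x,u}\in L^2(\Omega;C([0,T];H))\cap L^2((0,T)\times\Omega;H^1_0(\calo)),$$
which depends linearly and continuously on $(x,u)$ (see, e.g., \cite{DZ}). The equation is \emph{null controllable} in time $T$ if for each $x$ there is a control with $X^{x,u}(T)=0$. It is \emph{approximately controllable} if for each $x$ the states $X^{x,u}(T)$ are dense in $L^2(\Omega,\calf_T;H)$.

Put $e_k(\xi)=e^{ik\cdot\xi}$ for $k\in\zz^d$. We always assume (i). For the negative results we also assume \emph{one} of (ii) and (iii).
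\begin{itemize}
\item[(i)] {\it The $a_j$ are real functions in $L^\infty(\calo)$, and $\nu:=\sum_j|a_j|^2_\infty<\infty$.}

\item[(ii)] (Nondegenerate noise.) {\it There is $\gamma_0\in(0,1)$ such that, for each ball $B$ with $\overline B\subset\calo$ and each $k\in\zz^d$, one can write $e_k=\sum_jc_{jk}a_j$ on $B$ with
$$\Big(\sum_j|c_{jk}|^2\Big)^{1/2}\le C_B\exp(|k|^{\gamma_0}).$$}

\item[(iii)] (One Brownian motion.) {\it $W=a\beta$, where
\begin{equation}\label{e:a}
a=\bar a+\sum_{n\ge n_0}\epsilon_nb_n,\qquad
b_n(\xi)=\cos(K_n\xi_1)+\cos(K_n\xi_1+k_n\cdot\xi+\theta_n).
\end{equation}
Here $\bar a$ is any real $2\pi$-periodic trigonometric polynomial, $n_0\ge1$ is arbitrary, $K_n=2^{n^2}$ and $\epsilon_n=2^{-n^3}$.}
\end{itemize}
The sequence $(k_n,\theta_n)_{n\ge1}$ in \eqref{e:a} is obtained by listing the following blocks one after the other. Block $m$, for $m=1,2,\dots$, consists of the $2dm$ pairs $(2^iv,\theta)$, where $0\le i<m$, $v$ is a vector of the standard basis of $\rr^d$, and $\theta\in\{0,\pi/2\}$. Thus block $m$ occupies the indices $dm(m-1)<n\le dm(m+1)$. Since $|k_n|\le2^{n-1}\le K_n/2$, the frequencies of $b_n$ have modulus between $K_n/2$ and $2K_n$. In particular, $a\in C^\infty$, and $a\to\bar a$ in $C^\infty$ as $n_0\to\infty$.

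Only the behaviour of the solution in a ball disjoint from $\calo_0$ will be used.

\begin{definition}\label{d:sol}
Let $B\subset\calo$ be an open ball. A \emph{local solution} in $[0,T]\times B$ is an adapted process $X\in L^2(\Omega;C([0,T];L^2(B)))$ such that
\begin{equation}\label{e:loc}
d\langle X,\vf\rangle=\langle X,\Delta\vf\rangle\,dt+\sum_j\langle X,a_j\vf\rangle\,d\beta_j,\qquad\forall\vf\in C^\infty_c(B).
\end{equation}
\end{definition}

\paragraph{Notations.} We write $\langle f,g\rangle=\int fg\,d\xi$, and $|\cdot|_p$ for the $L^p$-norm. Test functions may be complex valued. We fix a ball $B=B(\xi_0,R)$ with
\begin{equation}\label{e:ball}
\overline B\subset\calo,\qquad R\le(1+\nu)^{-1/2},
\end{equation}
and set $B_r=B(\xi_0,r)$. A function with compact support in $B$ is identified with its $2\pi$-periodic extension. In Sections 2--5 and 8, constants depend only on $d$, $B$ and the $a_j$, unless a further dependence is indicated.

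Under (ii), we fix $\gamma_0<\gamma_1<\gamma<1$ and put $w(\rho)=\rho^{\gamma_1}$. Under (iii), we put $\gamma=1/3$ and $w(\rho)=\log^9(e^9+\rho)$. In both cases $w$ is nonnegative, increasing and concave on $[0,\infty)$, hence subadditive. Moreover, $w(\rho)/\log\rho\to\infty$ and $w(\rho)/\rho^\gamma\to0$ as $\rho\to\infty$. For a periodic function $\vf=\sum_k\hat\vf(k)e_k$, we set
$$[\vf]_-=\sum_ke^{w(|k|)/2}|\hat\vf(k)|,\qquad
[\vf]=\sum_ke^{w(|k|)}|\hat\vf(k)|,\qquad
[\vf]_+=\sum_ke^{|k|^\gamma}|\hat\vf(k)|.$$
These three norms are submultiplicative, and
\begin{equation}\label{e:norms}
|\vf|_\infty\le[\vf]_-\le[\vf]\le C[\vf]_+,\qquad[\Delta\vf]_-\le C[\vf].
\end{equation}
Let $\calg(B)=\{\vf\in C_c^\infty(B);\ [\vf]<\infty\}$.

We fix $\sigma\in(1,1/\gamma)$ and put $q=(1-\sigma\gamma)^{-1}>1$. Let $\varrho\ge0$ be a mollifier of Gevrey order $\sigma$ supported in the unit ball (see \cite[Section 1.3]{Ho}), and let $\varrho_\delta=\delta^{-d}\varrho(\cdot/\delta)$. For $0<\delta\le1$, a \emph{$\delta$-cutoff} is a function $\chi=f*\varrho_{\delta/4}$, with $|f|\le1$, which has compact support in $B$. If $B(y,r+\delta)\subset B$, the choice $f=\one_{B(y,r+2\delta/3)}$ gives a $\delta$-cutoff $\chi_{y,r,\delta}$ which equals $1$ on $B(y,r+\delta/3)$ and has compact support in $B(y,r+\delta)$. By Lemma \ref{l:gevrey} in the Appendix, cutoffs belong to $\calg(B)$, so $\calg(B)$ is dense in $L^2(B)$. Finally, we put
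$$D_\chi F=\Delta(\chi F)-\chi\Delta F=2\nabla\chi\cdot\nabla F+F\Delta\chi,\qquad\kappa=400.$$

\section{The main result}

\begin{theorem}\label{t:main}
Assume {\rm(i)} and either {\rm(ii)} or {\rm(iii)}, and let $B$ satisfy \eqref{e:ball}. There is $\lambda>0$ and, for each $\vf\in\calg(B)$, a constant $C_\vf$ such that
\begin{equation}\label{e:main}
\E|\langle X(0),\vf\rangle|^2\le C_\vf\,e^{2\lambda T}\,\E\int_B|X(T,\xi)|^2d\xi
\end{equation}
for all $T>0$ and all local solutions $X$ in $[0,T]\times B$.

Consequently, if $\calo_0$ is not dense in $\calo$, equation \eqref{e:eq} is neither null nor approximately controllable in any time. More precisely:
\begin{itemize}
\item[\rm(a)] If $x$ is not the zero function on $\calo\setminus\overline{\calo_0}$, there are $c,\lambda>0$ such that $\E|X^{x,u}(T)|_2^2\ge ce^{-2\lambda T}$ for all $T>0$ and all controls $u$.
\item[\rm(b)] For each $x\in H$ and $T>0$, the states $X^{x,u}(T)$ lie in a closed affine hyperplane of $L^2(\Omega,\calf_T;H)$.
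\end{itemize}
\end{theorem}

No bound on the size of the control is imposed in (a). The proof attaches to $X$ an object of the following kind.

\begin{definition}\label{d:diss}
Let $(\!(\cdot,\cdot)\!)$ be a continuous nonnegative Hermitian form on $L^2(B;\mathbb C)$. The seminorm $\|\vf\|=(\!(\vf,\vf)\!)^{1/2}$ is called \emph{dissipative} if
\begin{equation}\label{e:diss}
\sum_j\|a_j\vf\|^2+2\re(\!(\Delta\vf,\vf)\!)\le0,\qquad\forall\vf\in C_c^\infty(B).
\end{equation}
For such a seminorm and $0<r\le R$, we set
\begin{align*}
U(r)&=\sup\{\|\vf\|;\ \vf\in C_c^\infty(B_r),\ [\vf]\le1\},\\
V(r)&=\sup\{\|\vf\|;\ \vf\in C_c^\infty(B_r),\ [\vf]_-\le1\}.
\end{align*}
\end{definition}

Both functions are nondecreasing, and $U\le V<\infty$ by \eqref{e:norms}.

\begin{proposition}\label{p:harnack}
Under the hypotheses of Theorem {\rm\ref{t:main}}, for each $r\in[R/2,R)$ there is a constant $C_r$ such that every dissipative seminorm satisfies
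\begin{equation}\label{e:harnack}
V(r)\le C_r\,U(R/2).
\end{equation}
\end{proposition}

The essential point is that $C_r$ does not depend on the seminorm. Sections 4 and 5 contain the proof. We first derive the theorem from it.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\lambda>0$, and put $\eta^2=\E|X(T)|^2_{L^2(B)}$ and
$$N(\vf,\psi)=\E\int_0^Te^{2\lambda(t-T)}\langle X(t),\vf\rangle\overline{\langle X(t),\psi\rangle}\,dt,\qquad
(\!(\vf,\psi)\!)=N(\vf,\psi)+\eta^2\langle\vf,\overline\psi\rangle.$$
Let $\vf\in C_c^\infty(B)$. By \eqref{e:loc} and It\^o's formula for $e^{2\lambda(t-T)}|\langle X(t),\vf\rangle|^2$,
\begin{multline*}
e^{-2\lambda T}\E|\langle X(0),\vf\rangle|^2+2\lambda N(\vf,\vf)+\sum_jN(a_j\vf,a_j\vf)+2\re N(\Delta\vf,\vf)\\
=\E|\langle X(T),\vf\rangle|^2\le\eta^2|\vf|_2^2.
\end{multline*}
Poincar\'e's inequality and \eqref{e:ball} give $|\nabla\vf|_2^2\ge R^{-2}|\vf|^2_2\ge(1+\nu)|\vf|_2^2$. Hence $\sum_j|a_j\vf|_2^2-2|\nabla\vf|_2^2\le-|\vf|_2^2$. Multiplying this by $\eta^2$ and adding, we get
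\begin{equation}\label{e:ito}
e^{-2\lambda T}\E|\langle X(0),\vf\rangle|^2+2\lambda N(\vf,\vf)+\sum_j\|a_j\vf\|^2+2\re(\!(\Delta\vf,\vf)\!)\le0.
\end{equation}
Thus $\|\cdot\|$ is dissipative.

Let $R/2\le r<R$ and $\vf\in C_c^\infty(B_r)$ with $[\vf]\le1$. By \eqref{e:norms}, we have $\|\Delta\vf\|\,\|\vf\|\le CV(r)^2$. So \eqref{e:ito} and \eqref{e:harnack} yield
\begin{equation}\label{e:two}
e^{-2\lambda T}\E|\langle X(0),\vf\rangle|^2+2\lambda N(\vf,\vf)\le C'_r\,U(R/2)^2,
\end{equation}
where $C_r'$ is independent of $\lambda$, $T$ and $X$. Taking $r=R/2$ and the supremum over $\vf$, we find that
$$U(R/2)^2\le\frac{C'_{R/2}}{2\lambda}\,U(R/2)^2+|B|\eta^2.$$
We choose $\lambda=C'_{R/2}$. Then $U(R/2)^2\le2|B|\eta^2$, and \eqref{e:two} gives \eqref{e:main}.

If $B\cap\calo_0=\emptyset$, then $X^{x,u}$ is a local solution in $[0,T]\times B$. In case (a), we can choose such a ball, satisfying \eqref{e:ball}, and $\vf\in\calg(B)$ with $\langle x,\vf\rangle\ne0$. Thus (a) follows from \eqref{e:main}.

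For (b), take any such ball and a real $\vf\in\calg(B)$, $\vf\neq0$. By \eqref{e:main}, the map $X^{x,u}(T)|_B\mapsto\langle x,\vf\rangle$ is a well defined and bounded linear functional on a subspace of $L^2(\Omega,\calf_T;L^2(B))$. Hence there is $z_T\in L^2(\Omega,\calf_T;L^2(B))$ such that
\begin{equation}\label{e:cons}
\E\langle X^{x,u}(T),z_T\rangle=\langle x,\vf\rangle\qquad\mbox{for all $x\in H$ and all controls $u$.}
\end{equation}
The choice $x=\vf$ shows that $z_T\ne0$, which proves (b).
\end{proof}

\begin{remark}\label{r:path}
Estimate \eqref{e:main} has no pathwise counterpart. Assume (iii) and let $\partial\calo$ be smooth. The rescaling $X=e^Wy$ of \cite{BR} transforms \eqref{e:eq} into
$$y_t-\Delta y-2\nabla W\cdot\nabla y-\big(|\nabla W|^2+\Delta W-\tfrac12a^2\big)y=\one_{\calo_0}e^{-W}u.$$
For each fixed path this equation has bounded coefficients, and so it is null controllable by \cite{FI}. By Theorem \ref{t:main}, the resulting controls cannot be chosen adapted and square integrable.
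\end{remark}

\begin{remark}\label{r:local}
Since \eqref{e:main} is local, it is unaffected by boundary controls, by a second control in the diffusion term acting outside $B$, or by a change of the $a_j$ outside $B$. In particular, the second control in \cite{TZ} cannot in general be switched off on a ball disjoint from $\calo_0$. Also, if a term $\mu X\,dt$ with $\mu>\lambda$ is added to the right hand side of \eqref{e:eq}, then for $x$ as in (a) the mean square norm of the solution grows exponentially under every control.
\end{remark}

\section{A Harnack inequality for dissipative seminorms}

In this section and the next, $\|\cdot\|$ is an arbitrary dissipative seminorm. No constant depends on it. We first show that the heat flow contracts the seminorm, up to the error made by cutting off.

\begin{lemma}\label{l:heat}
Let $F$ be a smooth solution of $\partial_tF=\Delta F$ on $[t_1,t_2]\times\rr^d$, and let $\chi\in C_c^\infty(B)$. Then
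$$\|\chi F(t_2)\|\le\|\chi F(t_1)\|+\int_{t_1}^{t_2}\|D_\chi F(t)\|\,dt.$$
\end{lemma}

\begin{proof}
The function $v=\chi F$ satisfies $\partial_tv=\Delta v-D_\chi F$. By \eqref{e:diss}, we have $\frac d{dt}\|v\|^2\le2\|v\|\,\|D_\chi F\|$, and the assertion follows.
\end{proof}

The next lemma is an inequality of Bernstein type. It also allows us to separate the low frequencies of a test function from the high ones. We use Markov's inequality \cite[Theorem 5.1.8]{BE}: a real polynomial $y$ of degree at most $n$ satisfies
\begin{equation}\label{e:markov}
\max_{[0,t_0]}|y'|\le\frac{2n^2}{t_0}\max_{[0,t_0]}|y|.
\end{equation}
By the Hahn--Banach theorem, it also holds for polynomials with values in a seminormed space.

\begin{lemma}\label{l:markov}
There is $L_0$ with the following property. Let $r,\delta>0$, $r+\delta\le R$, and let $g\in C_c^\infty(B_r)$ with $[g]_+\le1$. Let $L\ge\max(L_0,\delta^{-q})$ be an integer, let $K\ge L^{3/\gamma}$, and put $\tau=(4L^4K^2)^{-1}$. If $P$ is a trigonometric polynomial with frequencies $|k|\le K$, and $Q$ is smooth and periodic, then
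\begin{multline}\label{e:lp}
\|Pg\|+K^{-4}\|\Delta(Pg)\|\le4\|(P+Q)g\|\\
+\Big\{e^{-L^2/2}\big([P]+|Q|_\infty\big)+e^{L^2}\big[e^{\tau\Delta}(Qg)\big]\Big\}U(r+\delta).
\end{multline}
Moreover,
\begin{equation}\label{e:mult}
\Big(\sum_j\|a_jPg\|^2\Big)^{1/2}\le3K^2\big(\|Pg\|+e^{-L^2/2}[P]\,U(r+\delta)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $n=L^2$, $t_0=K^{-2}$ and
$$y(t)=\sum_{j=0}^{n-1}\frac{t^j}{j!}\Delta^j(Pg),\qquad M=\max_{[0,t_0]}\|y\|.$$
By \eqref{e:markov}, $\|y'\|\le2L^4K^2M=M/(2\tau)$ on $[0,t_0]$. Hence $M\le\max_{[\tau,t_0]}\|y\|+M/2$. Since $2L^4\le K^2$, it follows that
\begin{equation}\label{e:extra}
\|Pg\|+K^{-4}\|\Delta(Pg)\|=\|y(0)\|+K^{-4}\|y'(0)\|\le2M\le4\max_{[\tau,t_0]}\|y\|.
\end{equation}
Let $\chi=\chi_{\xi_0,r,\delta}$. By Lemma \ref{l:gevrey}, $[\chi]\le e^{CL}$. Let $F(t)=e^{t\Delta}((P+Q)g)$, where $e^{t\Delta}$ is the periodic heat semigroup. As $y(t)$ is supported in $B_r$,
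\begin{equation}\label{e:three}
y(t)=\chi F(t)-\chi e^{t\Delta}(Qg)-\chi\big(e^{t\Delta}(Pg)-y(t)\big).
\end{equation}
We estimate the three terms for $\tau\le t\le t_0$.

Let $z\in\mathbb C^d$ be within distance $\delta/\kappa$ of $\supp\nabla\chi$. Then $\re z$ is at distance at least $\delta/4$ from the support of the periodic function $g$. For $0<t'\le t_0$, the Gaussian kernel therefore gives
$$|F(t',z)|\le2^{d/2}\exp\Big(\frac{\delta^2}{4\kappa^2t'}-\frac{\delta^2}{128\,t'}\Big)|(P+Q)g|_\infty
\le2^{d/2}e^{-L^4/200}\big([P]+|Q|_\infty\big),$$
because $\delta^2/t'\ge L^{-2}K^2\ge L^4$. By Lemmas \ref{l:heat} and \ref{l:gevrey},
$$\|\chi F(t)\|\le\|(P+Q)g\|+e^{CL-L^4/200}\big([P]+|Q|_\infty\big)U(r+\delta).$$
For the second term, we have
$$\|\chi e^{t\Delta}(Qg)\|\le e^{CL}\big[e^{\tau\Delta}(Qg)\big]U(r+\delta).$$
For the third, Taylor's formula for $e^{-t|k+l|^2}$ yields
$$\big[e^{t\Delta}(Pg)-y(t)\big]\le\frac1{n!}\sum_{k,l}|\hat P(k)|\,|\hat g(l)|\,e^{w(|k|)+w(|l|)}\Big(1+\frac{|l|}K\Big)^{2n}.$$
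Here $w(|l|)\le\frac12|l|^\gamma+C$ and, for large $L_0$,
$$2n\log\Big(1+\frac{|l|}K\Big)\le\frac{2n|l|^\gamma}{\gamma K^\gamma}\le\frac{2|l|^\gamma}{\gamma L}\le\frac12|l|^\gamma.$$
So the seminorm of the third term is at most $e^{CL-L^2}[P]\,U(r+\delta)$. Inserting these bounds in \eqref{e:extra} gives \eqref{e:lp}, if $L_0$ is large.

By \eqref{e:diss}, $\sum_j\|a_jPg\|^2\le2\|Pg\|\,\|\Delta(Pg)\|$. Hence \eqref{e:mult} follows from \eqref{e:lp} with $Q=0$.
\end{proof}

Hypotheses (ii) and (iii) enter only through the following estimate.

\begin{lemma}\label{l:multiplier}
There is $s_0$ with the following property. Let $r,\delta>0$, $r+\delta\le R$ and $s\ge\max(s_0,\delta^{-q})$. If $g\in C_c^\infty(B_r)$, $[g]_+\le1$, and $\psi$ is periodic with $[\psi]_-<\infty$, then
\begin{equation}\label{e:M}
\|\psi g\|\le e^s[\psi]_-\big(\|g\|+e^{-s^2/4}U(r+\delta)\big).
\end{equation}
\end{lemma}

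\begin{proof}
The Fourier series of $\psi$ converges uniformly, so it is enough to treat $\psi=e_k$. Assume (ii). We apply \eqref{e:mult} with $P=1$, $L=\lceil s\rceil$ and $K=L^{3/\gamma}$. By the Cauchy--Schwarz inequality,
$$\|e_kg\|\le\sum_j|c_{jk}|\,\|a_jg\|\le3C_BL^{6/\gamma}\exp(|k|^{\gamma_0})\big(\|g\|+e^{-s^2/2}U(r+\delta)\big).$$
Since $\exp(|k|^{\gamma_0})\le C[e_k]_-$, this gives \eqref{e:M} for large $s_0$. The proof under (iii) is given in Section 5.
\end{proof}

We come to the three-ball inequality. A test function near $\partial B_r$ is written as a multiple of the tail of a Gaussian centred further inside. The cost of this step is $e^{Cs}$, whereas the Gaussian has size $e^{-c\kappa^2s}$ at $\kappa$ times the distance.

\begin{lemma}\label{l:balls}
There is $h_0>0$ such that, if $0<h\le h_0$, $r\ge R/2$, $r+\kappa h\le R$ and $s=h^{-q-1}$, then
\begin{equation}\label{e:balls}
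V(r)\le e^{10s}\,U(r-h)+e^{-49\kappa s}\,U(r+\kappa h).
\end{equation}
\end{lemma}

\begin{proof}
Let $\vf\in C_c^\infty(B_r)$ with $[\vf]_-\le1$. Split $B_{r+h/4}$ into at most $Ch^{-d}$ measurable sets $E$ of diameter at most $h/4$. The $h$-cutoffs $\zeta=\one_E*\varrho_{h/4}$ add up to $1$ on $B_r$. We fix one of them and choose $y\in\overline B_{r-3h}$ with $\supp\zeta\subset B(y,4h)$. Put
$$\chi_0=\chi_{y,h,h},\qquad\chi=\chi_{y,\kappa h,h},\qquad t_2=\frac{h^2}s,\qquad t_1=\frac{t_2}{\kappa^2}.$$
Then $\supp\chi_0\subset B_{r-h}$ and $\supp\chi\subset B_{r+(\kappa-1)h}$. Let
$$G(t,z)=t^{-d/2}\exp\Big(-\frac1{4t}\sum_{i=1}^d(z_i-y_i)^2\Big).$$
If $\xi\in\rr^d$, $z\in\mathbb C^d$ and $|z-\xi|\le h/\kappa$, then $\re\sum_i(z_i-y_i)^2\ge\frac12|\xi-y|^2-h^2/\kappa^2$. Therefore,
\begin{equation}\label{e:gauss}
|G(t,z)|\le t_1^{-d/2}\exp\Big(\frac s4-\frac{|\xi-y|^2}{8t}\Big),\qquad t_1\le t\le t_2.
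\end{equation}
If, in addition, $\xi\in\supp\zeta$, then $|z-y|\le5h$ and $|1/G(t_2,z)|\le e^{25s/4}$.

We have $|\xi-y|\ge h$ on $\supp(\chi-\chi_0)$ and $|\xi-y|\ge\kappa h$ on $\supp\nabla\chi$. Also,
$$\frac{h^2}{8t_1}=\frac{\kappa^2h^2}{8t_2}=\frac{\kappa^2s}8=50\kappa s.$$
For any fixed $C$, we have $Ct_1^{-d/2}\exp(Ch^{-q})\le e^{s/2}$ if $h_0$ is small. So \eqref{e:gauss} and Lemma \ref{l:gevrey} give
\begin{gather*}
[\chi_0G(t_1)]\le e^s,\qquad[\chi G(t_2)]_+\le e^s,\qquad[\zeta/G(t_2)]_-\le e^{7s},\\
[(\chi-\chi_0)G(t_1)]+\sup_{t_1\le t\le t_2}[D_\chi G(t)]\le e^{s-50\kappa s}.
\end{gather*}
Let $g=e^{-s}\chi G(t_2)$. Then $[g]_+\le1$ and, by Lemma \ref{l:heat},
$$\|g\|\le U(r-h)+e^{-50\kappa s}U(r+\kappa h).$$
Since $\chi=1$ on $\supp\zeta$, we have $\zeta\vf=\psi g$, where $\psi=e^s\vf\,\zeta/G(t_2)$ satisfies $[\psi]_-\le e^{8s}$. We apply Lemma \ref{l:multiplier} with $\delta=h$ and with $r+(\kappa-1)h$ in place of $r$. For small $h_0$, it gives
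$$\|\zeta\vf\|\le e^{9s}\big(U(r-h)+2e^{-50\kappa s}U(r+\kappa h)\big).$$
Summing over $\zeta$ and using $2Ch^{-d}\le e^s$, we obtain \eqref{e:balls}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:harnack}]
Let $p=q+1$ and let $\theta>0$ be small. We set
$$\Psi(r)=\frac{20}{p\,\theta^{p+1}}\,(R-r)^{-p},\qquad\Theta=\sup_{0<r<R}e^{-\Psi(r)}U(r)\le U(R)<\infty.$$
For $R/2\le r<R$, let $h=\theta(R-r)$ and $s=h^{-p}$. Then
$$\frac{\Psi(r)-\Psi(r-h)}s=20\,\frac{1-(1+\theta)^{-p}}{p\theta},\qquad
\frac{\Psi(r+\kappa h)-\Psi(r)}s=20\,\frac{(1-\kappa\theta)^{-p}-1}{p\theta}.$$
These quotients do not depend on $r$, and they tend to $20$ and $20\kappa$ as $\theta\to0$. We fix $\theta<\min(h_0,1/\kappa)$ so that the first is at least $11$ and the second is at most $48\kappa$. Then \eqref{e:balls} gives
\begin{equation}\label{e:half}
e^{-\Psi(r)}V(r)\le(e^{-s}+e^{-\kappa s})\,\Theta\le\tfrac12\Theta,\qquad R/2\le r<R.
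\end{equation}
Since $U\le V$, it follows that $\Theta\le\max(U(R/2),\Theta/2)$, that is, $\Theta\le U(R/2)$. Inserting this in \eqref{e:half} proves \eqref{e:harnack} with $C_r=e^{\Psi(r)}$.
\end{proof}

\section{The case of one Brownian motion}

It remains to prove Lemma \ref{l:multiplier} under Hypothesis (iii). Now \eqref{e:diss} provides only the multiplier $a$. We recover the others from it in three steps. Lemma \ref{l:markov} isolates a single term $b_n$ of \eqref{e:a}. The low frequency part of $ab_n$ is a multiple of $1+\cos(k_n\cdot\xi+\theta_n)$. Finally, by binary expansion, $e_k$ is a short product of the functions $e_{\pm k_n}$.

Let $r,\delta,s,g$ be as in Lemma \ref{l:multiplier}, let $k\in\zz^d$, and put $L=\lceil s+|k|\rceil$. By the choice of $s_0$, we may suppose that $L$ is as large as needed. For a smooth periodic function $P$, we write
$$\caln(P)=\|Pg\|+e^{-L^2/4}U(r+\delta),\qquad|P|_A=\sum_l|\hat P(l)|.$$
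Define $m$ by $2^{m-1}\le L<2^m$, and let $n$ be any index in block $m$. Then $n$ is comparable to $\log^2L$. For large $L$ we therefore have $n>n_0$ and
\begin{equation}\label{e:sizes}
K_{n-1}\ge L^9,\qquad\frac{K_{n+1}}{K_n}\ge\frac{K_n}{K_{n-1}}\ge L^5,\qquad w(L^4K_{n+1})\le C\log^{36}L\le L.
\end{equation}
We may also suppose that $2|a|_A+2\le L$ and that the frequencies of $\bar a$ have modulus at most $L$.

\begin{lemma}\label{l:filter}
Let $L^9\le K\le K_{n+1}$. Let $P$ and $Q$ be smooth and periodic, with $|P|_A,|Q|_A\le L$. Assume that the frequencies of $P$ have modulus at most $K$, and those of $Q$ at least $L^4K$. Then
\begin{equation}\label{e:filter}
\caln(P)\le4\,\caln(P+Q),\qquad\caln(aP)\le4K^2\caln(P).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:sizes}, $[P]\le Le^L$. So the second inequality follows from \eqref{e:mult}.

For the first, put $\rho_0=L^4K/2$, and let $\tau$ be as in Lemma \ref{l:markov}. Then $w(\rho_0)\le L$ and $\tau\rho_0^2=L^4/16$. By the concavity of $w$,
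$$w(\rho)-\tau\rho^2\le(\rho/\rho_0)^2(L-L^4/16)\le L-L^4/16,\qquad\rho\ge\rho_0.$$
We have
$$\big[e^{\tau\Delta}(Qg)\big]\le\sum_{l',l}|\hat Q(l')|\,|\hat g(l)|\exp\big(w(|l'+l|)-\tau|l'+l|^2\big).$$
The terms with $|l'+l|\ge\rho_0$ contribute at most $Le^{L-L^4/16}$. In the other terms $|l|>\rho_0\ge L^{12}$. Since $[g]_+\le1$ and $\gamma=1/3$, they contribute at most $Le^{L-L^4}$. Hence the expression in braces in \eqref{e:lp} is at most $e^{-L^2/4}$ for large $L$, and the first inequality follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:multiplier} under {\rm(iii)}]
Let $l\in\zz^d$ with $|l|\le L$. By \eqref{e:filter},
$$\caln(ae_l)\le4K_n^2\,\caln(e_l).$$
For $i\in\{n-1,n\}$, let $a^{(i)}=\bar a+\sum_{n_0\le j\le i}\epsilon_jb_j$. The frequencies of $a^{(i)}e_l$ have modulus at most $3K_i$. Those of $(a-a^{(i)})e_l$ have modulus at least $K_{i+1}/4\ge3L^4K_i$. So \eqref{e:filter} gives $\caln(a^{(i)}e_l)\le4\,\caln(ae_l)$. Taking the difference, we obtain
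$$\caln(\epsilon_nb_ne_l)\le32K_n^2\,\caln(e_l).$$
A second multiplication by $a$, with $K=3K_n$ in \eqref{e:filter}, yields
\begin{equation}\label{e:second}
\caln(\epsilon_nab_ne_l)\le CK_n^4\,\caln(e_l).
\end{equation}
By the identity
$$(\cos\alpha+\cos\alpha')^2=1+\cos(\alpha'-\alpha)+\tfrac12\cos2\alpha+\tfrac12\cos2\alpha'+\cos(\alpha+\alpha')$$
and by \eqref{e:sizes}, we can write
$$\epsilon_nab_ne_l=P+Q,\qquad P=\epsilon_n^2\big(1+\cos(k_n\cdot\xi+\theta_n)\big)e_l,$$
where the frequencies of $Q$ have modulus at least $K_n/4\ge L^4K_{n-1}$. Those of $P$ have modulus at most $2L\le K_{n-1}$, because $|k_n|\le2^{m-1}\le L$. From \eqref{e:filter} and \eqref{e:second}, we get $\|Pg\|\le CK_n^4\,\caln(e_l)$. Consequently,
$$\|\cos(k_n\cdot\xi+\theta_n)\,e_lg\|\le CK_n^4\epsilon_n^{-2}\,\caln(e_l)\le\exp(C\log^6L)\,\caln(e_l).$$
This holds for every $n$ in block $m$. Combining the phases $0$ and $\pi/2$, we find that
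$$\caln(e_{l\pm2^iv})\le\exp(C\log^6L)\,\caln(e_l)$$
for $|l|\le L$, $0\le i<m$ and every vector $v$ of the standard basis.

The coordinates of $k$ have modulus less than $2^m$. Adding their binary digits one at a time, we pass from $0$ to $k$ in at most $dm$ such steps, and all intermediate vectors satisfy $|l|\le|k|\le L$. Hence
$$\|e_kg\|\le\exp(C\log^7L)\,\caln(1)\le\exp(\log^8L)\big(\|g\|+e^{-s^2/4}U(r+\delta)\big).$$
For large $s_0$, we have
$$\log^8L\le\log^8(3s)+\log^8(3+3|k|)\le s+w(|k|)/2.$$
This is \eqref{e:M} for $\psi=e_k$.
\end{proof}

\section{Examples}

We now apply Theorem \ref{t:main} to the two usual models of noise and to the adjoint equation.

\subsection{A smooth coefficient and one Brownian motion}

Let $W=a\beta$, with $a$ in the Fr\'echet space $C^\infty(\overline\calo)$ of restrictions to $\overline\calo$ of real smooth functions on $\rr^d$.

\begin{corollary}\label{c:one}
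There is a dense set of coefficients $a\in C^\infty(\overline\calo)$ for which conclusions {\rm(a)} and {\rm(b)} of Theorem {\rm\ref{t:main}} hold for every $\calo_0$ which is not dense in $\calo$.

Moreover, all $a$ in a residual subset of $C^\infty(\overline\calo)$ have the following property. For all $\calo_0$, $T$, $x$ and $u$, the equality $X^{x,u}(T)=0$ implies that $x=0$ a.e. in $\calo\setminus\overline{\calo_0}$.
\end{corollary}

\begin{proof}
The change of variables $(t,\xi)\to(\ell^2t,\ell\xi)$ replaces $a$ by $\ell a(\ell\,\cdot)$, so we may assume that $\overline\calo\subset(-\pi,\pi)^d$. Then trigonometric polynomials are dense in $C^\infty(\overline\calo)$, and so are the functions \eqref{e:a}. This proves the first assertion.

Let $B\subset\calo$ be a ball with rational centre and radius, and let $n\in\mathbb N$. Let $\Sigma(B,n)$ be the set of those $a$ for which there are $x$ and $u$ of norm at most $n$ such that $|x|_{H^{-1}(B)}\ge1/n$ and, with the control region $\calo\setminus\overline B$, $X^{x,u}(n)=0$.

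By Gronwall's lemma, the bounded linear map $(x,u)\mapsto X^{x,u}(n)$ depends continuously on $a\in L^\infty(\calo)$ in the operator norm. Bounded sequences of pairs $(x,u)$ have weakly convergent subsequences, and the embedding $L^2(B)\subset H^{-1}(B)$ is compact. Hence $\Sigma(B,n)$ is closed. It contains no function \eqref{e:a}, so it is nowhere dense. A control with $X^{x,u}(T)=0$ can be continued by zero after time $T$. Therefore every $a$ outside the countably many sets $\Sigma(B,n)$ has the stated property.
\end{proof}

In particular, the null controllability proved in \cite{Lu} for constant $a$ is lost under perturbations which are arbitrarily small in $C^\infty$. This includes the deterministic case $a=0$.

\subsection{Noise given by an eigenfunction expansion}

Let $\{\phi_j\}$ be an orthonormal basis of $H$ formed by Dirichlet eigenfunctions, $-\Delta\phi_j=\lambda_j\phi_j$. Let $W=\sum_j\mu_j\phi_j\beta_j$, which is a noise of the form considered in \cite{BR}.

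\begin{corollary}\label{c:eigen}
Assume that $\sum_j\mu_j^2|\phi_j|_\infty^2<\infty$ and that $|\mu_j|\ge c\lambda_j^{-m}$ for some $c>0$ and $m\in\mathbb N$. Then all the conclusions of Theorem {\rm\ref{t:main}} hold.
\end{corollary}

\begin{proof}
Take $\chi\in C_c^\infty(\calo)$ equal to $1$ on $B$, and put $c_{jk}=\mu_j^{-1}\langle\chi e_k,\phi_j\rangle$. Then $e_k=\sum_jc_{jk}\mu_j\phi_j$ on $B$, and
$$\Big(\sum_j|c_{jk}|^2\Big)^{1/2}\le c^{-1}|\Delta^m(\chi e_k)|_2\le C(1+|k|)^{2m}.$$
Thus (ii) holds.
\end{proof}

\subsection{The backward equation}

Assume (iii), and let $(\calf_t)_{t\ge0}$ be the augmented filtration of $\beta$. The adjoint of \eqref{e:eq} is
\begin{equation}\label{e:back}
\begin{array}{l}
dz+(\Delta z+aZ)\,dt=Z\,d\beta\quad\mbox{in }(0,T)\times\calo,\\[1mm]
z=0\ \mbox{ on }(0,T)\times\partial\calo,\qquad z(T)=z_T.
\end{array}
\end{equation}
For each $z_T\in L^2(\Omega,\calf_T;H)$ it has a unique adapted square integrable solution $(z,Z)$, and
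\begin{equation}\label{e:dual}
\E\langle X^{x,u}(T),z_T\rangle=\langle x,z(0)\rangle+\E\int_0^T\!\!\int_{\calo_0}uz\,d\xi\,dt
\end{equation}
(see \cite{HP}, \cite{LZ}). Unique continuation fails for this equation.

\begin{corollary}\label{c:back}
Let $B$ satisfy \eqref{e:ball}, let $T>0$, and let $\vf\in\calg(B)$ be real. Then, for a suitable $z_T$, the solution of \eqref{e:back} satisfies $z(0)=\vf$ and vanishes on $(0,T)\times(\calo\setminus\overline B)$ almost surely.
\end{corollary}

\begin{proof}
Take $\calo_0=\calo\setminus\overline B$ and $z_T$ as in \eqref{e:cons}. Since $x$ and $u$ are arbitrary, the assertion follows by comparing \eqref{e:cons} with \eqref{e:dual}.
\end{proof}

\section{Analytic noise}

We show here that the condition $\gamma_0<1$ in (ii) is sharp. The argument adapts the iteration of \cite{LR}, in the forms given to it in \cite{Mi} and \cite{AEWZ}.

Let $\calo=(0,\pi)^d$. We identify $H$ with the $2\pi$-periodic functions which are odd in each variable. We assume that the $a_j$ are $2\pi$-periodic, even in each variable, and that for some $\rho>0$
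\begin{equation}\label{e:an}
\nu_\rho:=\sum_j\Big(\sum_ke^{\rho|k|}|\hat a_j(k)|\Big)^2<\infty.
\end{equation}

\begin{proposition}\label{p:analytic}
Under these assumptions, equation \eqref{e:eq} is null controllable in every time $T>0$, for every nonempty open $\calo_0\subset\calo$.
\end{proposition}

\begin{proof}
Let $\Lambda=(-\Delta)^{1/2}$ and $|f|_{(\alpha)}=|e^{\alpha\Lambda}f|_2$. By \eqref{e:an} and Young's inequality, $\sum_j|a_jf|^2_{(\alpha)}\le\nu_\rho|f|^2_{(\alpha)}$ for $|\alpha|\le\rho$.

Let first $u=0$ on $[0,\tau]$, where $\tau\le1$, and put $\alpha(t)=-\rho(1-t/\tau)$. We apply It\^o's formula to the Fourier coefficients of $X$ and use $2\rho|k|/\tau-2|k|^2\le\rho^2/(2\tau^2)$. This gives
$$\frac d{dt}\E|X|^2_{(\alpha(t))}\le\Big(\frac{\rho^2}{2\tau^2}+\nu_\rho\Big)\E|X|^2_{(\alpha(t))},$$
and hence
\begin{equation}\label{e:smooth}
\E|X(\tau)|_2^2\le e^{C/\tau}\,\E|X(0)|^2_{(-\rho)}.
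\end{equation}

A function $\phi$ with $|\phi|_{(\rho)}<\infty$ extends holomorphically to $|\operatorname{Im}z|<\rho/2$, where it is bounded by $C|\phi|_{(\rho)}$. By the propagation of smallness for analytic functions (see \cite{Ve}, \cite{AEWZ}), there is $\vartheta\in(0,1)$, depending only on $d$, $\rho$ and $\calo_0$, such that $|\phi|_2\le C|\phi|_{L^2(\calo_0)}^\vartheta|\phi|_{(\rho)}^{1-\vartheta}$. So, for some $m\ge1$,
$$|\phi|_2^2\le\varepsilon^2|\phi|^2_{(\rho)}+\varepsilon^{-2m}|\phi|^2_{L^2(\calo_0)},\qquad0<\varepsilon\le1/2.$$
Given $f\in H$, let $\phi_f$ represent the functional $\langle f,\cdot\rangle$ in the scalar product defined by the right hand side. Put $v=-\varepsilon^{-2m}\one_{\calo_0}\phi_f$. Then $v$ depends linearly on $f$, and $f+v=\varepsilon^2e^{2\rho\Lambda}\phi_f$. Thus
$$|v|_2\le\varepsilon^{-m}|f|_2,\qquad|f+v|_{(-\rho)}\le\varepsilon|f|_2.$$

Now start from $X(0)=f\in L^2(\Omega,\calf_0;H)$. Take $u=v/\ell$ on $[0,\ell]$, where $\ell=\varepsilon^{2m+2}$, and $u=0$ afterwards. This control is adapted, and $\E|X(t)|^2_2\le C\varepsilon^{-2m}\E|f|_2^2$ for $t\le\ell$. We have
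$$X(\ell)=f+v+\int_0^\ell\Delta X\,dt+\int_0^\ell X\,dW$$
and $|\Delta X|_{(-\rho)}\le C|X|_2$. Hence $\E|X(\ell)|^2_{(-\rho)}\le C\varepsilon^2\E|f|_2^2$. Let $\tau\le1/2$ and $\varepsilon=e^{-c_1/\tau}$, with a large constant $c_1$. Then $\ell\le\tau$, and \eqref{e:smooth}, applied on $[\ell,2\tau]$, gives
\begin{equation}\label{e:step}
\E|X(2\tau)|_2^2\le e^{-1/\tau}\E|f|_2^2,\qquad\E\int_0^{2\tau}|u|_2^2\,dt\le e^{c_2/\tau}\E|f|_2^2,
\end{equation}
where $c_2$ does not depend on $\tau$.

We may assume that $T\le1$. Choose $b\in(0,1)$ with $b/(1-b)>c_2$. We use \eqref{e:step} on consecutive intervals of lengths $2\tau_i=T(1-b)b^i$, $i\ge0$. Since
$$\sum_{j<i}\frac1{\tau_j}=\frac b{1-b}\Big(\frac1{\tau_i}-\frac1{\tau_0}\Big),$$
the resulting control is square integrable. The states at the ends of the intervals tend to zero in $L^2(\Omega;H)$, and so $X(T)=0$.
\end{proof}

\begin{corollary}\label{c:sharp}
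Let $\calo=(0,\pi)^d$, let $\calo_0$ be open, nonempty and not dense in $\calo$, and let $\alpha,T>0$. For the noise
$$W(t,\xi)=\sum_{j\in\{0,1,2,\dots\}^d}e^{-|j|^\alpha}\cos(j_1\xi_1)\cdots\cos(j_d\xi_d)\,\beta_j(t),$$
equation \eqref{e:eq} is null controllable in time $T$ if and only if $\alpha\ge1$.
\end{corollary}

\begin{proof}
If $\alpha\ge1$, then \eqref{e:an} holds with $\rho=1/2$. Let $\alpha<1$. Given a ball $B$ with $\overline B\subset\calo$, choose a Gevrey function $\chi\in C_c^\infty(\calo)$, equal to $1$ on $B$, with $\sum_le^{|l|^\alpha}|\hat\chi(l)|<\infty$. The $j$-th coefficient in the cosine expansion of $\chi e_k$ is at most $C\sum_{j'}|\hat\chi(j'-k)|$ in modulus, where $j'=(\pm j_1,\dots,\pm j_d)$. Since $|j|^\alpha\le|j'-k|^\alpha+|k|^\alpha$, Hypothesis (ii) holds with $\gamma_0=\alpha$, and Theorem \ref{t:main} applies.
\end{proof}

\begin{remark}
For one Brownian motion, Corollary \ref{c:one} and Proposition \ref{p:analytic} place the threshold between $C^\infty$ and analyticity. We have not determined whether every Gevrey class of order greater than one contains a counterexample in this case.
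\end{remark}

\section{Appendix}

\begin{lemma}\label{l:gevrey}
Let $\chi$ be a $\delta$-cutoff and let $F$ be an entire function on $\mathbb C^d$.
\begin{itemize}
\item[\rm(j)] If $|F|\le M$ within distance $\delta/\kappa$ of $\supp\chi$, then $[\chi F]_+\le M\exp(C\delta^{-q})$.
\item[\rm(jj)] If $|F|\le M$ within distance $\delta/\kappa$ of $\supp\nabla\chi$, then $[D_\chi F]_+\le M\exp(C\delta^{-q})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f$ denote $\chi F$ in case (j) and $D_\chi F$ in case (jj). By the choice of $\varrho$,
$$|\partial^\alpha\chi|\le C^{|\alpha|+1}\delta^{-|\alpha|}(|\alpha|!)^\sigma.$$
Cauchy's inequalities give $|\partial^\alpha F|\le M(C/\delta)^{|\alpha|}|\alpha|!$ on the support of $f$. By Leibniz's rule, in both cases,
$$|\partial^\alpha f|_\infty\le MC^{|\alpha|+1}\delta^{-|\alpha|-2}(|\alpha|!)^\sigma.$$
For $k\ne0$, we integrate by parts $n$ times in the direction of the largest coordinate of $k$ and get
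$$|\hat f(k)|\le CM\delta^{-2}\Big(\frac{C_1n^\sigma}{\delta|k|}\Big)^n.$$
Taking for $n$ the integer part of $(\delta|k|/(eC_1))^{1/\sigma}$, we obtain
$$|\hat f(k)|\le CM\delta^{-2}\exp\big(-2c(\delta|k|)^{1/\sigma}\big)$$
for some $c>0$. This also holds for $k=0$. Since $\sigma\gamma<1$, Young's inequality gives
$$|k|^\gamma=\big((\delta|k|)^{1/\sigma}\big)^{\sigma\gamma}\,\delta^{-\gamma}\le c(\delta|k|)^{1/\sigma}+C\delta^{-q}.$$
Finally, $\sum_k\exp(-c(\delta|k|)^{1/\sigma})\le C\delta^{-d}$, and both assertions follow.
\end{proof}

\end{document}
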